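\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hyperbolic volume and balls of every radius]{Hyperbolic volume and balls of every radius\\ in the universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed hyperbolic $n$-manifold equipped with a second Riemannian metric. We prove that if the volume of the second metric is at most $\delta_n$ times the hyperbolic volume, then for every $R>0$ its universal cover contains a ball of radius $R$ that is larger than a hyperbolic ball of radius $R$. As $R\to0$, the constant $\delta_n$ can be taken arbitrarily close to the optimal value $1$, uniformly in the metric. This is Guth's macroscopic Schoen conjecture at all scales, up to a constant that becomes sharp at small scales. It implies Schoen's volume conjecture for scalar curvature in every dimension.
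\end{abstract}

\maketitle

\section{Introduction}

For a Riemannian manifold $Y$, let $V_R(Y)$ be the supremal volume of a ball of radius $R$ in $Y$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $n\geq3$ there is $\delta_n>0$, and for every $\varepsilon>0$ there is $R_0=R_0(n,\varepsilon)>0$, with the following properties. Let $M$ be a closed, oriented, connected Riemannian $n$-manifold, with universal cover $\widetilde M$, that admits a map of nonzero degree to a closed, oriented hyperbolic $n$-manifold $N$.
\begin{enumerate}[(1)]
\item If $\Vol M\leq\delta_n\Vol N$, then $V_R(\widetilde M)>V_R(\HH)$ for every $R>0$.
\item If $\Vol M\leq(1-\varepsilon)\Vol N$, then $V_R(\widetilde M)>V_R(\HH)$ for every $R\leq R_0$.
\end{enumerate}
\end{theorem}

The main case is where $M$ is $N$ with another metric. In that case Guth conjectures in~\cite{guth11} that $\Vol M<\Vol N$ already implies $V_R(\widetilde M)>V_R(\HH)$ for every $R$. Besson, Courtois, and Gallot~\cite{bcg} prove this for $R$ beyond a threshold that depends on the metric, and Chodosh and Vikman~\cite{cv} prove the full conjecture for $n=2$.

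Guth proves the case $R=1$ of part~(1). Braun and Sauer~\cite{bs} extend his theorem to a bound on the simplicial volume of any closed oriented manifold, and Alpert~\cite{alpert22} obtains explicit constants by means of Papasoglu's separating filtrations~\cite{papasoglu}. After work of Karam~\cite{karam}, Balacheff and Karam~\cite{bk}, Sabourau~\cite{sabourau}, and Alpert~\cite{alpert24}, Zhang~\cite{zhang} reaches all $R\geq1$.

What is new in Theorem~\ref{thm:main} is that $R$ may be arbitrarily small. The covering and filtration methods lose a dimensional factor in the volumes of balls; for example, the threshold for the volume of unit balls in~\cite{alpert22} is $1/n!$, far below the Euclidean value $\omega_n$. At small radii no such loss is affordable. Even the weaker conclusion $V_R(\widetilde M)\geq\omega_nR^n$ is a case of a conjecture of Gromov~\cite{gromov86}, known for the torus as the generalized Geroch conjecture~\cite{guth10}. Part~(1) requires the next term in the expansion of $V_R(\HH)$ as well, and part~(2) requires its exact coefficient.

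That term is scalar curvature. For a fixed metric, the limit $R\to0$ of part~(1) is the hyperbolic case of Gromov's conjectured inequality between scalar curvature and simplicial volume, a proof of which appears in~\cite{openai}. The same limit of part~(2) is Schoen's conjecture~\cite{schoen}, which is known in dimensions $2$ and $3$ and is listed as open above them in~\cite{renorm}. The theorem is stronger than these limits, because $R_0$ does not depend on the metric and nothing is assumed at scales below $R$. We do not prove Guth's conjecture itself: at a fixed radius our constant is less than $1$, and we do not compute it.

The proof has three ingredients. The first is a supply of convex functions on $\HH$ with bounded gradient and large Hessian determinant. They take the role of Brenier potentials in the transport proof of the Euclidean isoperimetric inequality (see~\cite{cnv,serre}). The second is a barycenter map in the style of~\cite{bcg}, except that the convex functions that define the map are adapted to the map itself through a fixed point theorem. This produces an isoperimetric inequality on a cover of $M$, with an unknown weight. The third is a flow of shrinking balls that turns the isoperimetric inequality into a bound on volumes of balls, whatever the weight is. For surfaces, a weight of this kind comes from uniformization and is used in~\cite{cv}.

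Section~\ref{sec:prelim} collects facts about convex functions, and Section~\ref{sec:convex} constructs the ones we need. Section~\ref{sec:proof} contains the barycenter map, the flow, and the proof of Theorem~\ref{thm:main}. Section~\ref{sec:cor} deduces Schoen's conjecture and a bound on simplicial volume.

\section{Preliminaries on convex functions}\label{sec:prelim}

Throughout, $n\geq3$, $n'=n/(n-1)$, and $\omega=\omega_n$. Positive constants $c$ and $C$ may change from line to line. We fix a point $o\in\HH$ and a Busemann function on $\HH$. Its gradient $X$ satisfies $\abs X=1$ and $\nabla X=\mathrm{Id}-X\otimes X$. We write $\CC$ for the set of convex $1$-Lipschitz functions on $\HH$.

\subsection{Newton tensors}

Let $\psi$ be a smooth convex function on $\HH$. We put $H=\Hess\psi$, $s=\abs{\nabla\psi}$, and $\theta=\nabla\psi/s$. Let $\sigma_k$ be the $k$th elementary symmetric function of the eigenvalues of $H$. Let $A_k$ be the same function for the restriction of $H$ to $\theta^\perp$, and let $B_k=\sigma_k-A_k$. Quantities with a negative index are zero, and $A_n=0$.

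The \textbf{\textit{Newton tensors}} are defined by $T_0=\mathrm{Id}$ and $T_{k+1}=\sigma_{k+1}\mathrm{Id}-T_kH$; see~\cite{reilly}. They are positive semidefinite and satisfy
\[\tr T_k=(n-k)\sigma_k,\qquad T_k(\theta,\theta)=A_k,\qquad \dv T_k=(n-k)T_{k-1}\nabla\psi,\]
the last formula being the Ricci identity in curvature $-1$. Hence for any function $g$,
\begin{equation}\label{eq:div}
\dv\big(g(s)T_k\nabla\psi\big)=g\big[(k+1)\sigma_{k+1}+(n-k)s^2A_{k-1}\big]+sg'B_{k+1}.
\end{equation}
In an orthonormal basis containing $\theta$, we call a $k\times k$ minor of $H$ \textbf{\textit{mixed}} if none of its rows, or none of its columns, is indexed by $\theta$. By the Cauchy--Schwarz inequality for $\Lambda^kH$, a mixed minor has absolute value at most $(A_k\sigma_k)^{1/2}$.

Now consider a hypersurface with unit normal $\theta$ and shape operator $h=\nabla\theta$. Write $X=X^\top+u\theta$. Along the hypersurface, $\nabla u=(h-u)X^\top$ and $\nabla X^\top=\mathrm{Id}-X^\top\otimes X^\top-uh$. The Newton tensors $T_k(h)$ are divergence-free by the Codazzi equation, so
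\begin{equation}\label{eq:hyp}
\dv\big(T_k(h)X^\top\big)=(n-1-k)\sigma_k(h)-T_k(h)(X^\top,X^\top)-(k+1)u\,\sigma_{k+1}(h).
\end{equation}

\subsection{Nonsmooth functions}

A convex function on $\HH$ is semiconvex in charts. So it has a Hessian almost everywhere in the sense of Alexandrov, and we use the notation above for that Hessian. The next lemma is standard; compare~\cite{aa}.

\begin{lemma}\label{lem:measures}
To each convex $\psi$ on $\HH$ one can assign nonnegative measures $\Theta_k(\psi)$ on $T\HH$, depending weakly continuously on $\psi$ under locally uniform convergence. The measure $\Theta_k(\psi)$ is the sum of $(\nabla\psi)_*(\sigma_k\,d\mathrm{vol})$ and a measure lying over a null set. The second summand vanishes if $\psi$ is locally $C^{1,1}$.
\end{lemma}

\begin{proof}
In a chart, choose $C$ so that $\psi+C\abs y^2$ is uniformly convex, and let $\Phi$ be its Legendre transform. Then $\Phi$ is $C^{1,1}$, and $y=\nabla\Phi(z)$, $p=z-2Cy$ parametrizes the graph of the subdifferential of $\psi$. For smooth $\psi$, the form $\sigma_k\,d\mathrm{vol}$ is $dz$ times a linear combination of minors of $D^2\Phi$, with coefficients continuous in $(y,p)$. This expression defines $\Theta_k$ in general. Minors of gradients are weakly continuous along uniformly Lipschitz sequences, which gives continuity. The area formula, applied on $\{\det D^2\Phi>0\}$ and on its complement, gives the decomposition.
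\end{proof}

For convex $\psi$ and measurable $\rho\colon\HH\to[0,1]$ with compact support, we define
\[\GG(\rho,\psi)=n\int\rho^{1/n'}(\det\Hess\psi)^{1/n}.\]
The integrand is concave and homogeneous of degree one in $(\rho,\Hess\psi)$, and it vanishes when $\rho=0$. So $\GG$ is concave. By Reshetnyak's theorem~\cite[Theorem~2.38]{afp}, it is upper semicontinuous under locally uniform convergence of $\psi$ and weak$^*$ convergence of $\rho$ with supports in a fixed compact set.

\section{Convex functions with large determinant}\label{sec:convex}

Let $\kappa_n=\sqrt{(n-1)/(n+2)}$. This section proves the following proposition, which does not involve $M$.

\begin{proposition}\label{prop:convex}
There is a function $\gamma\colon(0,\infty)\to(0,\infty)$, depending only on $n$, with $\inf\gamma>0$ and $\liminf_{r\to0}\gamma(r)\geq\kappa_n$, such that the following holds. For each measurable $\rho\colon\HH\to[0,1]$ with compact support and $\int\rho=V=\omega r^n>0$, there is $\psi\in\CC$ with
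\[\GG(\rho,\psi)\geq nV\sqrt{r^{-2}+\gamma(r)^2}.\]
\end{proposition}

In Euclidean space a Brenier potential gives this with $\gamma=0$, because $\int\det\Hess\psi$ is the volume of the unit ball. In $\HH$ that integral is larger, and our task is to bound the surplus from below. The support of $\rho$ may be long and thin, so we cannot work in a single chart.

\subsection{A form on the unit tangent bundle}

Put $m=n-1$. At a point $(y,\theta)$ of the unit tangent bundle $S\HH$, complete $\theta$ to an oriented orthonormal frame $\theta,e_1,\dots,e_m$. This gives a coframe consisting of the contact form $\alpha$, horizontal forms $\vartheta_i=\langle dy,e_i\rangle$, and vertical forms $\varpi_i=\langle\nabla\theta,e_i\rangle$, with $d\alpha=\sum\varpi_i\wedge\vartheta_i$. The \textbf{\textit{order}} of a form is the largest number of vertical factors in any of its terms. Exterior differentiation raises the order by at most one. Let $\eta_{ij}$ be the result of replacing $\varpi_i$ and $\varpi_j$ by $\vartheta_i$ and $\vartheta_j$ in $\varpi_1\wedge\dots\wedge\varpi_m$.

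The next lemma is a pointwise form of an inequality between curvature integrals of convex bodies, of the kind studied in~\cite{gs}. The use of Rumin's differential to compute first variations is taken from~\cite{bb}.

\begin{lemma}\label{lem:form}
On $S\HH$ there are a bounded smooth $m$-form $\eta$ and a bounded smooth $(m-1)$-form $\xi$, both of order at most $m-2$, with the following properties.
\begin{enumerate}[(a)]
\item At each point there is a frame in which $\eta=\sum_{i<j}c_{ij}\eta_{ij}$, with all $c_{ij}\geq c>0$.
\item We have $d(\eta+\alpha\wedge\xi)=\alpha\wedge\beta$. The pullback of $\beta$ by the unit normal of any hypersurface with $h\geq0$ is at most $C\sigma_{m-1}(h)$ times the area form.
\end{enumerate}
\end{lemma}

\begin{proof}
We regard $u=\langle X,\theta\rangle$ as a function on $S\HH$. For functions on $[-1,1]$, let
\[\mathcal Mg=-(1-u^2)g''+(m+2)ug'+2(m-1)g.\]
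This is the invertible operator $-\Delta+2(m-1)$ on zonal functions on the sphere $S^{m+2}$. The solution of $\mathcal Mg_0=\delta_0$ is positive and Lipschitz, and it satisfies $ug_0'\leq0$. Choose a smooth $q\geq0$ that is supported in $[-\epsilon,\epsilon^2]$, constant on $[-\epsilon/2,0]$, and nonincreasing in $\abs u$ on each side of $0$. Normalize it by $\int(-uq)\,du=1$, and solve $\mathcal Mg=-uq$. As $\epsilon\to0$, the right side stays bounded in $L^1$ and tends to $\delta_0$. So $g\to g_0$ uniformly, $g'$ stays bounded, and $g'\to g_0'$ uniformly away from $0$. We may therefore fix $\epsilon$ so that
\[g>0\qquad\text{and}\qquad 2g-(1-u^2)(ug)'=(1+u^2)g-(1-u^2)ug'>0\qquad\text{on }[-1,1].\]
In a frame that diagonalizes $g\,\mathrm{Id}-(ug)'X^\top\otimes X^\top$ on $\theta^\perp$, let $c_{ij}$ be the sum of the $i$th and $j$th eigenvalues. This defines a smooth form $\eta$ satisfying (a). Its pullback to a hypersurface has density
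\[P_1=2g\,\sigma_{m-2}(h)-(ug)'\,T_{m-2}(h)(X^\top,X^\top).\]

Wedging with $d\alpha$ is an isomorphism from $(m-1)$-forms to $(m+1)$-forms on $\ker\alpha$. So, as in~\cite{rumin}, there is a unique $\xi$ with no factor of $\alpha$ such that $d(\eta+\alpha\wedge\xi)$ has the form $\alpha\wedge\beta$. Then $\xi$ has order at most $m-2$, and $\beta$ has order at most $m-1$. These forms are invariant under the orientation-preserving isometries that preserve $X$, so they are bounded.

Let $E$ be the density of $\beta$ on a hypersurface. Then $E=E_0+\dots+E_{m-1}$, where $E_k$ is a combination of $k\times k$ minors of $h$ with bounded coefficients. To prove (b), it suffices to show that $E_k=0$ for $k<m-2$, and that $E_{m-2}\leq0$ when $h\geq0$.

By Stokes' theorem, $E$ is the first variation of $\int P_1$ under compactly supported normal variations. By~\eqref{eq:hyp}, $\dv(g(u)T_{m-2}(h)X^\top)=P_1-P_2$, where
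\[P_2=(m-1)ug\,\sigma_{m-1}(h)-g'\,\big(T_{m-2}(h)h\big)(X^\top,X^\top).\]
So $E$ is also the first variation of $\int P_2$. Now $P_2$ is homogeneous of degree $m-1$ in $h$. On the normal graph of $\epsilon\phi$ over a totally geodesic hyperplane $L$, we have $h=\epsilon(\phi\,\mathrm{Id}-\nabla^2\phi)+O(\epsilon^2)$. Thus $E=O(\epsilon^{m-2})$, which shows that $E_k=0$ for $k<m-2$. Moreover, $E_{m-2}(\phi\,\mathrm{Id}-\nabla^2\phi)$ is the Euler--Lagrange expression of $\int_LP_2(\phi\,\mathrm{Id}-\nabla^2\phi)$.

Suppose $0<\abs u<1$. The expression $E_{m-2}$ is invariant under the group $O(m-1)$ that fixes $X^\top$. So it equals a function of $u$ times the sum of the principal minors that involve the direction $X^\top$, plus another function of $u$ times the sum of those that do not. Radial functions $\phi$ determine both coefficients. In suitable polar coordinates on $L$ we have $X^\top=\tanh r\,\partial_r$ and $u=\pm1/\cosh r$. If $z=\phi\sinh r-\phi_r\cosh r$, then $\phi\,\mathrm{Id}-\nabla^2\phi$ has radial eigenvalue $z_r/\cosh r$, and its other eigenvalues equal $z/\sinh r$. Therefore
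\[P_2\sinh^{m-1}r=(m-1)ug\,z^{m-1}+\big[(m-1)ug-(1-u^2)g'\big]\tanh r\,(z^{m-1})_r.\]
Using $u_r=-u\tanh r$, we find that this equals $u(1-u^2)(\mathcal Mg)z^{m-1}$ up to a total derivative. Substituting $\mathcal Mg=-uq$ and varying $\phi$ gives
\[E_{m-2}\sinh^{m-1}r=-\frac{m-1}{\cosh r}\,\big(q(u)\tanh^2r\;z^{m-2}\big)_r.\]
The function $q(u)\tanh^2r$ is nonnegative and nondecreasing in $r$, so both coefficients are nonpositive. The remaining values of $u$ follow by continuity.
\end{proof}

\subsection{Estimating the surplus}

We call $\psi$ \textbf{\textit{regular}} if it is smooth, $H>0$, $\psi$ attains its minimum, and $\{s\leq t\}$ is compact for all $t<1$. For regular $\psi$ and $k\leq n-2$, we put
\[W_k(t)=\int_{\{s<t\}}\frac{A_k}{s^k},\qquad W=W_{n-2},\qquad S(a,b)=\sum_{k\leq n-2}\int_{\{a<s<b\}}\sigma_k.\]
We will see that $W$ measures the surplus.

\begin{lemma}\label{lem:SW}
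For $0<a<b<t<1$ and regular $\psi$, we have $S(a,b)\leq C(n,a,b,t)\,W(t)$.
\end{lemma}

\begin{proof}
Write $\bar A_k$ and $\bar\sigma_k$ for the integrals of $A_k$ and $\sigma_k$ over a set $\{a'<s<b'\}$, where $a/2<a'<b'<t$. Write $S=\sum_{k\leq n-2}\bar\sigma_k$. We use $\lesssim$ for an inequality in which the right side is taken over a slightly larger interval, and the constant is at most a power of the inverse of the enlargement. Let $\zeta(s)$ be a cutoff between the two intervals.

First, for $k\leq n-3$, integrate the divergence of $\zeta T_k(h)X^\top$ over each level set of $\psi$, and then over the levels. Here $h=H|_{\theta^\perp}/s$. The first two terms of~\eqref{eq:hyp} together are at least $\sigma_k(h)$. The derivative of $\zeta$ contributes $\zeta'\langle H\theta,T_k(h)X^\top\rangle$, which in an eigenbasis of $h$ is a combination of mixed minors of size $k+1$. So $\bar A_k\lesssim(\bar A_{k+1}S)^{1/2}$. Since $\bar A_{n-2}\leq W(t)$, we obtain
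\begin{equation}\label{eq:A}
\bar A_k\lesssim W(t)^{\epsilon_k}S^{1-\epsilon_k},\qquad\epsilon_k=2^{k+2-n},\quad k\leq n-2.
\end{equation}

Second, for $k\leq n-3$, integrate
\[\dv(\zeta T_kX)=\zeta\big[(n-k)\sigma_k-T_k(X,X)+(n-k)sT_{k-1}(\theta,X)\big]+\zeta'\,(T_kH)(\theta,X).\]
We have $0\leq T_k\leq\sigma_k$, $0\leq T_kH\leq\sigma_{k+1}$, and $T_{k-1}(\theta,X)^2\leq A_{k-1}\sigma_{k-1}$. So
\begin{equation}\label{eq:sigma}
\bar\sigma_k\lesssim\bar\sigma_{k+1}+(\bar A_{k-1}S)^{1/2}.
\end{equation}

Third, pull back the forms of Lemma~\ref{lem:form} by $\theta$. Let $G(s)$ decrease from $1$ to $0$ within the larger interval, with $-G'\geq c$ on the smaller one. The pulled-back forms grow at most like $\mathrm{dist}^{3-n}$ at the minimum of $\psi$, so Stokes' theorem gives
\[\int(-G')\,ds\wedge\eta=\int G\,\alpha\wedge\beta+\int G'\,ds\wedge\alpha\wedge\xi.\]
The forms $ds$ and $s\varpi_i$ are the rows of $H$. So $ds\wedge\eta\geq cs^{3-n}B_{n-2}\,d\mathrm{vol}$, by (a). The first integral on the right is at most $CW(t)$, by (b). The last integrand is a combination of mixed minors of size at most $n-2$. Thus
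\begin{equation}\label{eq:top}
\bar\sigma_{n-2}\lesssim W(t)+\sum_{k\leq n-2}(\bar A_kS)^{1/2}.
\end{equation}

Now combine~\eqref{eq:A}, \eqref{eq:sigma}, \eqref{eq:top}, and Young's inequality. For an exponent $j=j(n)$ we get
\[S(a',b')\leq\tfrac12S(a'-\tau,b'+\tau)+C\tau^{-j}W(t).\]
Iterate this with values of $\tau$ that decrease geometrically, with ratio close to $1$ and small sum. Since $S(a/2,t)$ is finite, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:small}
Let $0<a'<a<b<b'<1$ and $\epsilon>0$. There is $\epsilon'>0$ such that every regular $\psi\in\CC$ with $S(a',b')\leq\epsilon'$ satisfies
\[\sum_{k\leq n-3}\int_{\{a<s<b\}}\sigma_k\leq\epsilon\,S(a',b').\]
\end{lemma}

\begin{proof}
Cover $\HH$ by unit balls whose triples have bounded overlap, and use normal coordinates on each triple. For a fixed large $C$, the function $F=\psi+C\abs y^2$ has $D^2F\geq\mathrm{Id}$, and $D^2F$ is comparable to $H+\mathrm{Id}$. Its Legendre transform $\Phi$ satisfies $0<D^2\Phi\leq\mathrm{Id}$. Under $z=\nabla F(y)$, the function $s$ is uniformly Lipschitz in $z$, and $\sigma_j(D^2\Phi)\,dz$ is comparable to $\sum_{k\leq n-j}\sigma_k\,dy$. So it suffices to prove the following for cubes $Q$ of a fixed small size in the variable $z$: if $\int_{3Q}\sigma_2(D^2\Phi)$ is small, then $\int_Q\sigma_3(D^2\Phi)$ is at most a small multiple of it.

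Let $\Phi_L$ be the restriction of $\Phi$ to a translate $L$ of a coordinate $3$-plane. Apply the isoperimetric inequality in $\mathbb R^3$ to the images of concentric cubes under the injective map $\nabla\Phi_L$, and average over the cubes. For a cutoff $\zeta$ between $2Q$ and $3Q$, this gives
\[\int_{Q\cap L}\det D^2\Phi_L\leq Ce(L)^{3/2},\qquad\text{where }e(L)=\int_L\zeta\,\sigma_2(D^2\Phi_L).\]
The function $e(L)$ is uniformly Lipschitz under translations of $L$. Indeed, $T_1(D^2\Phi_L)$ is divergence-free, so one integration by parts removes the third derivatives from the derivative of $e$. The integral of $e(L)$ over the translates is small, so its supremum is small. Integrating over the translates and summing over the coordinate $3$-planes finishes the proof.
\end{proof}

\begin{lemma}\label{lem:surplus}
Let $\psi\in\CC$, and suppose that $\psi-d(o,\cdot)$ is bounded below. There is a nondecreasing function $W\colon(0,1)\to[0,\infty)$ with the following properties.
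\begin{enumerate}[(1)]
\item On $[0,1)$, the distribution of $s$ under $\Theta_n(\psi)$ is $s^{n-1}(n\omega+W(s))\,ds$.
\item For $0<t<1$, we have $\int_{\{t/4<s<t/2\}}\sigma_{n-2}\leq C(n)\,t^{n-2}W(t)$.
\item Given $0<t<t'<1$ and $\epsilon>0$, there is $\epsilon'>0$, independent of $\psi$, such that $W(t')\leq\epsilon'$ implies
\[\int\frac{(t^2-s^2)_+}{2}\,\sigma_{n-2}\leq\int_0^ts^{n-1}W(s)\,ds+\epsilon W(t').\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\psi$ is regular, and take $W$ as above. In~\eqref{eq:div}, let $k=n-1$ and $g=G(s)s^{-n}$, where $G$ vanishes near $1$. The flux out of a small neighborhood of the minimum tends to $n\omega G(0)$. So
\[\int(-G')s^{1-n}\sigma_n=n\omega G(0)+\int G\,dW,\]
which is (1). Part (2) is Lemma~\ref{lem:SW} applied to $\psi/t$.

For (3), let $k=n-3$, and let $g$ vanish on $[t,\infty)$ with $sg'=s^{2-n}(t^n-s^n)_+/n$. Then $(n-2)g+sg'=(t^2-s^2)_+/2$ and $\abs g\leq Cs^{2-n}$. Thus~\eqref{eq:div} gives the inequality in (3) with error $CW_{n-4}(t)$. For $n=3$ there is no error. For $n\geq4$, let $G$ decrease from $1$ to $0$ on $[t,t'']$, where $t<t''<t'$. Integrate $\dv(GX)$ if $n=4$. If $n\geq5$, integrate~\eqref{eq:div} with $k=n-5$ and $g=Gs^{4-n}$. In both cases we find
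\[W_{n-4}(t)\leq C\sum_{k\leq n-3}\int_{\{t<s<t''\}}\sigma_k.\]
Lemmas~\ref{lem:SW} and~\ref{lem:small} now give (3).

For general $\psi$, mollify by averaging over isometries near the identity, and take a convex combination with $\log\cosh d(o,\cdot)$. This gives regular $\psi_j\in\CC$ that converge to $\psi$ and satisfy $\psi_j\geq d(o,\cdot)-C$. By convexity, for each $t<1$ the sets $\{\abs{\nabla\psi_j}\leq t\}$ are uniformly bounded. By Lemma~\ref{lem:measures} and (1), the corresponding monotone functions $W$ converge at the continuity points of a monotone limit. All three statements pass to the limit.
\end{proof}

\subsection{Solving a Monge--Amp\`ere equation}

The next proof follows Alexandrov's method of prescribing finitely many masses.

\begin{lemma}\label{lem:exist}
Let $\rho$ be as in Proposition~\ref{prop:convex}, and let $\delta>0$. There are $p>0$ and $\psi\in\CC$, with $\psi-d(o,\cdot)$ bounded below, such that
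\[\Theta_n(\psi)=(\nabla\psi)_*\big(\beta(s)^n\rho\,d\mathrm{vol}\big),\qquad\text{where }\beta(s)=\max(\delta s,p).\]
In particular, $\det H=\beta(s)^n\rho$ almost everywhere.
\end{lemma}

\begin{proof}
Approximate $\rho\,d\mathrm{vol}$ by masses $V_1,\dots,V_k$ at points $y_1,\dots,y_k$ of its support, with $\sum V_i=V$. Choose $K\geq1$ so that the closed balls $B(y_i,1/K)$ are disjoint. For $h\in\mathbb R^k$, let $\psi_h$ be the largest member of $\CC$ that lies below all the obstacles $h_i+Kd(y_i,\cdot)^2$. It depends continuously on $h$, and it can touch the $i$th obstacle only within distance $1/(2K)$ of $y_i$. Also $\psi_h-\psi_h(o)\geq d(o,\cdot)-C$, where $C$ depends only on the support of $\rho$.

The function $\psi_h$ is locally $C^{1,1}$. To see this, let $\tau_t$ be translation by $t$ along a geodesic through a given compact set. The function $\frac12(\psi_h\circ\tau_t+\psi_h\circ\tau_{-t})-Ct^2$ belongs to $\CC$. It lies below the $i$th obstacle on $B(y_i,1/K)$, and hence everywhere. So it is at most $\psi_h$, which bounds the second differences of $\psi_h$.

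Almost everywhere on $\{s=1\}$ we have $H\theta=0$. At a point where $s<1$ and $H>0$, we could raise $\psi_h$ slightly within $\CC$, unless it touches an obstacle there. So $\det H=0$ almost everywhere off the contact set.

By Lemma~\ref{lem:surplus}(1), the integral $\int\beta(s)^{-n}\det H$ decreases strictly from $\infty$ to $0$ as $p$ increases. Let $p(h)$ be the value for which it equals $V$, and let $V_i(h)$ be the contribution of $B(y_i,1/K)$. These depend continuously on $h$, by Lemma~\ref{lem:measures}. Take $h=-Dx$, where $x$ ranges over the standard simplex and $D$ is large. If $x_i=0$, then the $i$th obstacle is not touched and $V_i(h)=0$. So the map $x\mapsto(V_i(h)/V)_i$ sends each face of the simplex into itself, and it is therefore onto. Thus we can arrange that $V_i(h)=V_i$ for all $i$.

Finally, refine the approximation, let $K\to\infty$, and normalize $\psi_h(o)=0$. The numbers $p$ stay bounded below by Lemma~\ref{lem:surplus}(1). They stay bounded above because the mass of $\Theta_n$ over a compact set is bounded on $\CC$. By Lemma~\ref{lem:measures}, a subsequential limit has the required properties.
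\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:convex}]
Take $\psi$ and $p$ from Lemma~\ref{lem:exist}, with $\delta=\delta(n)$ to be chosen. Let $W$ be as in Lemma~\ref{lem:surplus}, and put $K=n\omega+W$ and $J=\int_0^1s^{n-1}W\,ds$. The distribution of $s$ under $\rho\,d\mathrm{vol}$ has density $f=\beta^{-n}s^{n-1}K$ on $[0,1]$. So
\[V=\int_0^1f\,ds,\qquad\GG(\rho,\psi)=n\int_0^1\beta f\,ds.\]
Since $\det H\leq\beta^n$, the inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:amgm}
\sigma_{n-2}\geq\tbinom n2\beta^{-2}\det H.
\end{equation}
By Lemma~\ref{lem:surplus}(1) and~(2), there are then $c_1,c_2>0$, depending only on $n$, with
\begin{equation}\label{eq:growth}
W(t)\geq c_1t^2\beta(t)^{-2}K(t/4),\qquad J\geq c_2\max(p,\delta)^{-2}.
\end{equation}

Suppose that $p<\delta$. Then $V\geq c_2\delta^{-n-2}$, so $1/r\leq\delta/16$ if $\delta$ is small enough. We also require $c_1\delta^{-2}\geq2$. We claim that $f(t/4)/4\leq f(t)/2$ for all $t$. For $t\geq p/\delta$ this follows from~\eqref{eq:growth}, and for smaller $t$ it holds because $\beta$ is constant. So at least half of the mass of $f$ lies in $[1/4,1]$. Hence $\GG\geq nV\delta/8$, which is the required bound with $\gamma=\delta/16$. This case does not occur for small $r$.

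Suppose that $p\geq\delta$. Then $\beta=p$, so $\GG=nVp$ and $(pr)^n=1+J/\omega$. By~\eqref{eq:growth}, $(pr)^2\geq1+cp^{-2}$. Separating the cases $(pr)^2\leq2$ and $(pr)^2>2$, we get $p^2-r^{-2}\geq\min(c,\delta^2)/2$.

It remains to consider a sequence with $r\to0$ along which $p^2-r^{-2}$ stays bounded. Then
\[p^2-r^{-2}=\Big(\frac2{n\omega}+o(1)\Big)p^2J,\]
and $W(t')=O(p^{-2})$ for each $t'<1$. By~\eqref{eq:amgm} and Lemma~\ref{lem:surplus}(3), for each $t<1$ we have
\[\liminf p^2J\geq\binom n2\int_0^t\frac{t^2-s^2}2\,n\omega s^{n-1}\,ds=\binom n2\frac{\omega t^{n+2}}{n+2}.\]
Letting $t\to1$ gives $\liminf(p^2-r^{-2})\geq\kappa_n^2$.
\end{proof}

We restate the result in the form in which it is used. For $\kappa>0$ and $0<t_0\leq\pi/2$, let
\[I(V)=\max_{0\leq t\leq t_0}n\big(\omega^{1/n}V^{1/n'}\cos t+\kappa V\sin t\big).\]
For $V=\omega r^n$, the maximum occurs at $t=\min(\arctan\kappa r,t_0)$. Differentiating shows that $I$ is increasing and concave. We call $(\kappa,t_0)$ \textbf{\textit{admissible}} if for every $\rho$ there is $\psi\in\CC$ with $\GG(\rho,\psi)\geq I(\int\rho)$.

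\begin{corollary}\label{cor:admissible}
The pair $(\kappa,\pi/2)$ is admissible for some $\kappa=\kappa(n)>0$. For every $\kappa<\kappa_n$, the pair $(\kappa,t_0)$ is admissible for some $t_0=t_0(n,\kappa)>0$.
\end{corollary}

\begin{proof}
For the first statement, take $\kappa=\inf\gamma$. For the second, choose $r_0$ so that $\gamma\geq\kappa$ on $(0,r_0]$. For $r\geq r_0$, the quantity $\sqrt{r^{-2}+\gamma^2}-r^{-1}$ has a positive lower bound, and we take $\kappa t_0$ below that bound.
\end{proof}

\section{Main proof}\label{sec:proof}

Let $M$ and $N$ be as in Theorem~\ref{thm:main}, and fix an admissible pair $(\kappa,t_0)$. Let $\Gamma=\pi_1(N)$, and let $\widehat M\to M$ be the pullback of the covering $\HH\to N$. The map of nonzero degree, which we take to be smooth, lifts to an equivariant map $f_0\colon\widehat M\to\HH$. Each component of $\widehat M$ is covered by $\widetilde M$, so $V_R(\widehat M)\leq V_R(\widetilde M)$. We identify functions and measures on $M$ with their lifts to $\widehat M$. In Propositions~\ref{prop:weight} and~\ref{prop:flow}, constants may depend on $M$, $N$, and $f_0$.

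A \textbf{\textit{family}} consists of a compact parameter space with a finite measure $dj$, and Lipschitz functions $\varphi_j\colon\widehat M\to[0,1]$. We require that the functions be supported in a common compact set and depend continuously on $j$ in $C^0\cap W^{1,n}$. If $F_j$ are functions on $\widehat M$, we write
\[\langle F\rangle(y)=\sum_{\gamma\in\Gamma}\int F_j(\gamma y)\,dj,\]
which is a function on $M$.

Informally, the plan is this. The barycenter map shows that each family obeys the isoperimetric inequality with profile $I$, on average, for some weight $v$. All we know about $v$ is its $L^{n'}$ norm. So we must use the bound on volumes of balls to build a family whose perimeter density $\langle\abs{\nabla\varphi}\rangle$ is small at essentially every point. Metric balls do not suffice, because the radii at which they grow slowly vary from point to point. We will use sets of the form $\{y:d(x,y)<r(y)\}$ instead.

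\subsection{The barycenter map}

\begin{proposition}\label{prop:weight}
For every family and every $\epsilon>0$, there is a function $v\geq0$ on $M$ such that the measure $\nu=v^{n'}d\mathrm{vol}$ has total mass $\Vol N$, and
\[\int_Mv\,\langle\abs{\nabla\varphi}\rangle+\epsilon\geq\int\!\!\int_0^1I\big(\nu\{\varphi_j>a\}\big)\,da\,dj.\]
\end{proposition}

\begin{proof}
Both sides depend continuously on $\varphi_j$, uniformly over all such $v$. So we may assume that the family is finite. For a large integer $L$, write each $\varphi_j$ as the average of the functions $\min(1,(L\varphi_j-k)_+)$ with $0\leq k<L$. This does not change the left side. Thus it suffices to prove, for any finite family with weights $a_j$, that there is such a $v$ with
\begin{equation}\label{eq:weight}
\int_Mv\,\langle\abs{\nabla\varphi}\rangle+C\epsilon\geq\sum_ja_jI\Big(\int\varphi_j^{n'}\,d\nu\Big),
\end{equation}
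where $C$ does not depend on $\epsilon$ or on the family.

Given a tuple $\psi=(\psi_j)$ of members of $\CC$ that vanish at $o$, let $f(y)$ be the point $z\in\HH$ that minimizes
\[\sum_{j,\gamma}a_j\varphi_j(\gamma y)\psi_j(\gamma z)+\frac\epsilon2\,d(z,f_0(y))^2.\]
This function of $z$ is uniformly convex. So $f\colon\widehat M\to\HH$ is equivariant and Lipschitz, and it depends continuously on $\psi$. It also stays within a distance of $f_0$ that does not depend on $\psi$. The induced map $M\to N$ has nonzero degree, so it is onto. Hence there are measures $\nu$ on $M$ that it pushes forward to the volume of $N$.

For each such $\nu$, the measure $f_*(\varphi_j^{n'}\nu)$ has a density $\rho_j\leq1$, supported in a fixed compact set. Assign to $\psi$ the set of all tuples $(\rho_j)$ that arise in this way. Conversely, assign to a tuple $(\rho_j)$ the set of all $\psi$ with $\GG(\rho_j,\psi_j)\geq I(\int\rho_j)$ for every $j$. This set is nonempty by admissibility. Both correspondences have convex values and closed graphs, for the locally uniform topology on $\psi$ and the weak$^*$ topology on $\rho$. The Kakutani--Fan--Glicksberg theorem gives a fixed point of their product. From now on, $\psi$, $f$, $\nu$, and $\rho$ belong to this fixed point.

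Let $J_f=\abs{\det df}$. For every Borel set $E\subseteq M$ we have $\nu(E)\leq\Vol f(E)\leq\int_EJ_f$. So $\nu=v^{n'}d\mathrm{vol}$ for a function $v$ that vanishes almost everywhere on $\{J_f=0\}$.

At almost every $y$ with $J_f>0$, all the functions $\psi_j\circ\gamma$ are twice differentiable at $f(y)$. At such a point we differentiate the equation for the minimum and obtain
\[A\,df=-\sum_{j,\gamma}a_j\nabla(\psi_j\circ\gamma)\otimes d(\varphi_j\circ\gamma)+\epsilon B,\qquad A\geq\sum_{j,\gamma}a_j(\varphi_j\circ\gamma)\Hess(\psi_j\circ\gamma).\]
Here $\abs B\leq\mathrm{Lip}(f_0)$, because the inverse of the exponential map of $\HH$ is $1$-Lipschitz. The sum of the singular values of the right side is at most $\langle\abs{\nabla\varphi}\rangle+C\epsilon$. That of the left side is at least $n\abs{\det(A\,df)}^{1/n}$. By Minkowski's determinant inequality,
\[nJ_f^{1/n}\big\langle\varphi\cdot(\det\Hess\psi)^{1/n}\circ f\big\rangle\leq\langle\abs{\nabla\varphi}\rangle+C\epsilon.\]
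Multiply by $v$ and integrate over $M$. By the area formula, the $j$th term on the left becomes
\[na_j\int_{\HH}(\det\Hess\psi_j)^{1/n}(z)\sum_{y\in f^{-1}(z)}\bigg(\frac{(\varphi_jv)^{n'}}{J_f}(y)\bigg)^{1/n'}dz.\]
The inner sum is at least $\rho_j(z)^{1/n'}$. So the term is at least $a_j\GG(\rho_j,\psi_j)\geq a_jI(\int\rho_j)$, which proves~\eqref{eq:weight}.
\end{proof}

The next lemma replaces $I$ by an expression that can be estimated pointwise.

\begin{lemma}\label{lem:jensen}
Let $\varphi\colon\widehat M\to[0,1]$ have compact support. Let $b\geq0$ and $t\in[0,t_0]$ be measurable functions with $\int\varphi b^n\leq\omega$. Then for $\nu=v^{n'}d\mathrm{vol}$,
\[\int_0^1I\big(\nu\{\varphi>a\}\big)\,da\geq n\int\big(v\varphi^{1+1/n}b\cos t+\kappa v^{n'}\varphi\sin t\big).\]
\end{lemma}

\begin{proof}
By approximation we may assume that $b>0$. Let $E=\{\varphi>a\}$ and $\mu(a)=\omega^{-1}\int_Eb^n$. Then $q=b^n/(\omega\mu(a))$ is a probability density on $E$. Since $I$ is concave,
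\[I(\nu(E))\geq\int_Eq\,I(v^{n'}/q)\geq n\int_E\big(v\mu(a)^{-1/n}b\cos t+\kappa v^{n'}\sin t\big).\]
Now integrate in $a$. Because $\int_0^1\mu\leq1$, Jensen's inequality gives $\int_0^\varphi\mu^{-1/n}\,da\geq\varphi^{1+1/n}$.
\end{proof}

\subsection{A flow of shrinking balls}

Fix $R>0$ and $\ell>0$. Put $t(r)=\min(r/\ell,\pi/2)$, and assume that $t(R)\leq t_0$. Define $u$ by $u(0)=0$ and $u'(r)=\ell\sin t(r)$. We use $U=u(r)$ as the radial variable, and we regard $t$ and $e=\frac12(u')^2$ as functions of $U$. Then
\[\frac{de}{dU}=\cos t,\qquad e\leq\frac{\ell^2}2,\qquad cU\leq e\leq U\quad\text{for }0\leq U\leq u(R).\]
We also define
\[g(w)=\begin{cases}w/2&\text{if }w\leq\ell,\\ \ell\log(w/\ell)+\ell^2/(2w)&\text{if }w\geq\ell,\end{cases}\]
and we put
\[D(w)=g(w)-\frac{\ell^2\sin^2t(R)}{2w},\qquad\Lambda=\int_0^{u(R)}\sin t\,dU=\ell\int_0^R\sin^2t(r)\,dr.\]

\begin{proposition}\label{prop:flow}
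Suppose that $V_R(\widehat M)<\omega w_0^n$, and let $\epsilon>0$. There are a family $(\varphi_j)$ and measurable functions $b_j\geq0$ and $t_j\in[0,t_0]$, with $\int\varphi_jb_j^n\leq\omega$, such that almost everywhere on $M$,
\[\langle\varphi\sin t\rangle\geq\Lambda-\epsilon,\qquad\langle\abs{\nabla\varphi}\rangle-n\langle\varphi^{1+1/n}b\cos t\rangle\leq nD(w_0)+\mathrm{err},\]
where $\Vert\mathrm{err}\Vert_{L^n(M)}\leq\epsilon$.
\end{proposition}

\begin{proof}
We choose parameters $\eta$, $T$, $\iota$, and $p$, in that order.

\emph{The flow.} For small $\eta>0$, let $\chi$ be a smooth nonincreasing function that equals $1$ on $(-\infty,1-\eta]$ and $0$ on $[1,\infty)$, with $\chi-\chi^{1+1/n}\leq C\eta\abs{\chi'}$. A rescaling of the usual smooth step function has this property. Let $G_0=V_R(\widehat M)/(\omega w_0^n)<1$. Fix a smooth convex function $\Phi_0$, with $\Phi_0'\leq1$, that vanishes on $(-\infty,G_0]$ and is positive elsewhere. Put $\Phi(G)=G+p\Phi_0(G)$.

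For positive functions $U$ and $w$ on $M$, and for $x,y\in\widehat M$, we define
\begin{gather*}
\varphi_x(y)=\chi\Big(\frac{u(d(x,y))}{U(y)}\Big),\qquad G(x)=\frac1\omega\int\varphi_xw^{-n}\,dy,\qquad m(x)=\Phi'(G(x)),\\
Q(y)=\int m(x)\varphi_x(y)\,dx,\qquad Q_U(y)=\int m(x)\,\partial_U\varphi_x(y)\,dx.
\end{gather*}
Here $\partial_U\varphi_x\geq0$ is the derivative with respect to the value $U(y)$. We solve the system
\begin{equation}\label{eq:flow}
\dot U=-Q,\qquad\dot w=-\frac{wQ_U}n,\qquad U(0)=u(R),\quad w(0)=w_0,
\end{equation}
in a time variable $\tau$. The right side is locally Lipschitz on the set of positive pairs in $\mathrm{Lip}(M)\times C(M)$.

Where $\partial_U\varphi_x\neq0$, we have $1-\eta\leq u(d)/U\leq1$. Therefore
\begin{equation}\label{eq:Z}
\nabla\varphi_x=\partial_U\varphi_x\,(\nabla U-Z_x),\qquad Z_x=\frac U{u(d)}\nabla_yu(d),\qquad\frac{\abs{Z_x}^2}2\leq\frac{e(U)}{(1-\eta)^2}.
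\end{equation}
Let $\bar Z$ be the mean of $Z_x$ with respect to $m\,\partial_U\varphi_x\,dx$. Then $\nabla\dot U=-Q_U(\nabla U-\bar Z)$. Since $1\leq m\leq1+p$, we have $Q\leq C_pU$ and $Q_U\leq C_p$. So on bounded time intervals $U$ and $w$ stay bounded away from zero, and $\nabla U$ stays bounded. Thus the solution exists for all $\tau\geq0$.

\emph{Bounds that do not depend on $p$.} Equation~\eqref{eq:flow} is designed to conserve $\int_M\Phi(G)$. Indeed, by $\Gamma$-invariance we may exchange the roles of $x$ and $y$, which gives
\[\frac d{d\tau}\int_M\Phi(G)\,dx=\frac1\omega\int_M\Big(Q_U\dot U-nQ\frac{\dot w}w\Big)w^{-n}\,dy=0.\]
Initially $G\leq G_0$. So at all times
\begin{equation}\label{eq:conserved}
\int_M\big(G+p\Phi_0(G)\big)\leq\Vol M.
\end{equation}
We also have $\int\varphi_x(y)\,dx\geq cU(y)^{n/2}$. Together with~\eqref{eq:conserved}, this gives
\begin{equation}\label{eq:apriori}
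\int_MU^{n/2}w^{-n}\leq C,\qquad\dot U\leq-cU^{n/2}.
\end{equation}
So we can choose $T$, independently of $p$, such that at time $T$ both $\sup U$ and $\Vert U/w\Vert_{L^n}$ are as small as we like.

Our family is indexed by pairs $(x,\tau)$, with $x$ in a compact fundamental domain and $0\leq\tau\leq T$. Its measure is $m\,dx\,d\tau$, and its angles are $t(U)$. Then
\[\langle\varphi\sin t\rangle=\int_0^TQ\sin t(U)\,d\tau=\int_{U(T)}^{u(R)}\sin t\,dU\geq\Lambda-\epsilon.\]

\emph{The perimeter.} Let $\beta=\min(w,\ell)$. For a constant $K=1+O(\eta)$, to be chosen in a moment, consider at each point the quantity
\[L=ng(w)-\frac{ne(U)}w+\frac{\abs{\nabla U}^2}{2K^2\beta}.\]
Since $w\,d\beta/dw\leq\beta$, the flow equations give
\[-\dot L+\frac{nQ\cos t}w\geq Q_U\bigg[wg'(w)+\frac ew+\frac{\langle\nabla U,\nabla U-\bar Z\rangle}{K^2\beta}-\frac{\abs{\nabla U}^2}{2nK^2\beta}\bigg].\]
We have $wg'+e/w\geq\beta/2+e/\beta$. This is an equality for $w\leq\ell$, and for $w\geq\ell$ it follows from $e\leq\ell^2/2$. Hence
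\begin{equation}\label{eq:L}
-\dot L+\frac{nQ\cos t}w\geq Q_U\bigg[\frac\beta2+\frac e\beta+\frac{\frac12\abs{\nabla U}^2-\langle\nabla U,\bar Z\rangle}{K^2\beta}\bigg].
\end{equation}
On the other hand, apply the inequality $\abs Y\leq K\beta/2+\abs Y^2/(2K\beta)$ to $Y=\nabla U-Z_x$. By~\eqref{eq:Z},
\[\int m\abs{\nabla\varphi_x}\,dx\leq KQ_U\bigg[\frac\beta2+\frac e{(1-\eta)^2K^2\beta}+\frac{\frac12\abs{\nabla U}^2-\langle\nabla U,\bar Z\rangle}{K^2\beta}\bigg].\]
The choice of $\chi$ gives
\[\frac nw\int m\big(\varphi_x-\varphi_x^{1+1/n}\big)\,dx\leq\frac{C\eta\,UQ_U}w\leq C_1\eta\,Q_U\frac e\beta.\]
Define $K$ by $(1-\eta)^{-2}K^{-2}+C_1\eta=1$, and take $\eta$ so small that $K^{-n}>G_0$. Combining the last two estimates with~\eqref{eq:L}, we get
\[\int m\Big(\abs{\nabla\varphi_x}-n\varphi_x^{1+1/n}\frac Kw\cos t\Big)\,dx\leq-K\dot L.\]
Now $L(0)=nD(w_0)$ and $L(T)\geq-nU(T)/w(T)$. So integrating over time proves the second inequality of the proposition for $b=K/w$. The error is $n(K-1)D(w_0)+nKU(T)/w(T)$, which is small in $L^n$.

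\emph{The constraint on $b$.} The choice $b=K/w$ satisfies $\int\varphi_xb^n\leq\omega$ unless $G(x)>K^{-n}$. In that case we call $(x,\tau)$ \textbf{\textit{heavy}}. For heavy indices, we set $b=K/w$ on $\{U\geq\iota\}$ and $b=0$ elsewhere.

Let $Q_*$ be the part of $Q$ that comes from heavy indices. The change in $b$ adds an error of at most $nK\int_0^T1_{\{U<\iota\}}Q_*w^{-1}\,d\tau$. At each point, $\int_0^T1_{\{U<\iota\}}Q\,d\tau\leq\iota$. So by H\"older's inequality, the $n$th power of the $L^n$ norm of this error is at most
\[C\iota^{n-1}\int_0^T\!\!\int_MQ_*w^{-n}\,dy\,d\tau=C\omega\iota^{n-1}\iint_{\text{heavy}}mG\,dx\,d\tau.\]
For heavy indices, $mG\leq(1+p)G\leq C_\eta\Phi(G)$. So by~\eqref{eq:conserved} the last expression is at most $C_\eta T\iota^{n-1}$, whatever $p$ is. We choose $\iota$ to make it small.

It remains to check that $G_\iota(x)=\omega^{-1}\int_{\{U\geq\iota\}}\varphi_xw^{-n}$ is at most $K^{-n}$. By~\eqref{eq:apriori}, the function $G_\iota$ has a Lipschitz constant that does not depend on $p$ or $\tau$. If $G_\iota$ exceeded $K^{-n}$ somewhere, then $G\geq G_\iota\geq(G_0+K^{-n})/2$ on a ball whose radius does not depend on $p$. For large $p$, this contradicts~\eqref{eq:conserved}.
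\end{proof}

\subsection{Putting the estimates together}

We write $\lambda=(\Vol N/\Vol M)^{1/n}$.

\begin{lemma}\label{lem:combined}
If $V_R(\widetilde M)=\omega w^n$, then $D(w)\geq\kappa\lambda\Lambda$.
\end{lemma}

\begin{proof}
For $w_0>w$, take the family from Proposition~\ref{prop:flow}, and then the weight from Proposition~\ref{prop:weight}. By Lemma~\ref{lem:jensen},
\[n\kappa(\Lambda-\epsilon)\Vol N\leq nD(w_0)\int_Mv+\epsilon\Vert v\Vert_{L^{n'}}+\epsilon.\]
H\"older's inequality gives $\int_Mv\leq(\Vol N)^{1/n'}(\Vol M)^{1/n}=\lambda^{-1}\Vol N$. Letting $\epsilon\to0$, we see that $D(w_0)>0$ and that $D(w_0)\geq\kappa\lambda\Lambda$. Now let $w_0\to w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $x=\lambda R$ and $y=w/R$, so that $y^n=V_R(\widetilde M)/(\omega R^n)$. Let $y_{\mathbb H}$ be the corresponding number for $\HH$. Then
\[y_{\mathbb H}=1+\kappa_n^2R^2/6+O(R^4),\qquad\log y_{\mathbb H}\leq\min(R^2,R).\]
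For $0<t\leq t_0$, apply Lemma~\ref{lem:combined} with $\ell=R/t$. Since $g(w)\leq w/2$, we have $D(w)\leq w-\ell\sin t$. So
\begin{equation}\label{eq:final}
y\geq\frac{\sin t}t+\frac{\kappa x}t\int_0^1\sin^2(ta)\,da\geq1-\frac{t^2}6+\frac{\kappa xt(1-t^2)}3.
\end{equation}

For part (2), we have $\lambda\geq\lambda_0=(1-\varepsilon)^{-1/n}>1$. Choose $\kappa<\kappa_n$ with $\kappa^2(2\lambda_0-1)>\kappa_n^2$, and take $t_0$ from Corollary~\ref{cor:admissible}. For small $R$ we may put $t=\kappa R$ in~\eqref{eq:final}, which gives
\[y\geq1+\kappa^2(2\lambda_0-1)R^2/6-\lambda_0\kappa^4R^4/3.\]
This exceeds $y_{\mathbb H}$ for all $R$ below a bound that depends only on $n$ and $\varepsilon$.

For part (1), use the admissible pair $(\kappa,\pi/2)$. Taking $t=\min(\kappa x,1/2)$ in~\eqref{eq:final} gives $y\geq1+t^2/12$. When $x\geq\pi$, we also apply Lemma~\ref{lem:combined} with $\ell=1/\lambda$. Then $\Lambda\geq\ell R/2$ and $D(w)\leq\ell\log^+(w/\ell)+\ell/2$, so $\log^+(xy)\geq(\kappa x-1)/2$. We use the first bound for bounded $x$ and the second for large $x$. The result is a constant $c_n>0$ with
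\begin{equation}\label{eq:all}
\log y\geq c_n\min(\lambda^2R^2,\lambda R)\qquad\text{for all }R>0.
\end{equation}
If $\lambda\geq\max(1,2/c_n)$, then $y>y_{\mathbb H}$ for all $R$.
\end{proof}

\section{Scalar curvature and simplicial volume}\label{sec:cor}

The first corollary contains Schoen's conjecture, which is the case where $M$ is $N$ with another metric. For a non-orientable hyperbolic manifold, one passes to the orientation cover.

\begin{corollary}
Let $M$ and $N$ be as in Theorem~\ref{thm:main}. If the scalar curvature of $M$ is at least $-n(n-1)$, then $\Vol M\geq\Vol N$.
\end{corollary}

\begin{proof}
Suppose that $\Vol M<\Vol N$. After we scale $M$ up slightly, this inequality still holds, and the scalar curvature is strictly greater than $-n(n-1)$. The expansion
\[\Vol B(x,R)=\omega R^n\Big(1-\frac{\mathrm{Scal}(x)}{6(n+2)}R^2+O(R^4)\Big)\]
is uniform in $x$. So $V_R(\widetilde M)<V_R(\HH)$ for all small $R$, which contradicts Theorem~\ref{thm:main}(2).
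\end{proof}

The second corollary restates our estimate in the form used in~\cite{bs,alpert22}. Those papers treat all closed oriented manifolds, while we need a hyperbolic structure. In exchange, the bound tends to zero as the volume of unit balls approaches the Euclidean value.

\begin{corollary}
Let $M$ be a closed, oriented, connected Riemannian manifold of dimension $n\geq3$ that also admits a hyperbolic metric. Let $L=\log(V_1(\widetilde M)/\omega_n)$. Then $L>0$, and the simplicial volume of $M$ satisfies
\[\Vert M\Vert_\Delta\leq C_n\,(L^{n/2}+L^n)\Vol M.\]
\end{corollary}

\begin{proof}
By~\eqref{eq:all} with $R=1$, we have $L>0$ and $\lambda\leq C_n\max(\sqrt L,L)$. By the theorem of Gromov and Thurston~\cite{gromov82}, $\Vert M\Vert_\Delta$ is a dimensional constant times the hyperbolic volume, which equals $\lambda^n\Vol M$.
\end{proof}

Rescaled hyperbolic metrics show that this dependence on $L$ is the best possible, both as $L\to0$ and as $L\to\infty$.

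\end{document}
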